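\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsfonts, amssymb, enumerate}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\avg}[1]{\langle #1 \rangle}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\lo}{\underline{\phi}}
\newcommand{\hi}{\overline{\phi}}

\begin{document}
\title[Rate of exponential decay in the RFIM]{The rate of exponential decay in the two-dimensional random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Correlations in the two-dimensional Ising model in a Gaussian random field of variance $v$ decay exponentially, but the best known bound on the decay length has been doubly exponential in $1/v$. This article shows that the decay length is at most $\exp(C(1+v^{-2/3}))$ at every temperature, and proves a matching lower bound at zero temperature. This answers a question of Ding and Wirth. The proof does not use the tortuosity of disagreement paths, and applies to all ferromagnetic interactions of finite range. For the nearest neighbor model at positive temperature, it also gives exponential decay for every nondegenerate field distribution.
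\end{abstract}

\maketitle

\section{Introduction}
Let $(J_{xy})_{x,y\in\zz^2}$ be symmetric, translation invariant coupling constants in $[0,1]$ that vanish unless $0<|x-y|\le r$, where $r\ge1$. The nearest neighbor model is the case $r=1$, with $J_{xy}=1$ when $|x-y|=1$. Fix a finite set $\Lambda\subseteq\zz^2$, a real field $\phi=(\phi_x)$ and a boundary condition $\gamma\in\{-1,1\}^{\zz^2\setminus\Lambda}$. A configuration $\sigma\in\{-1,1\}^{\zz^2}$ that agrees with $\gamma$ outside $\Lambda$ has energy
\[
H_\phi(\sigma):=-\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{xy}\sigma_x\sigma_y-\sum_{x\in\Lambda}\phi_x\sigma_x .
\]
The Gibbs measure at inverse temperature $\beta$ gives $\sigma$ a weight proportional to $e^{-\beta H_\phi(\sigma)}$, and is uniform on the ground states if $\beta=\infty$. Write $\avg{\cdot}_\gamma$ for its expectation. In the random field Ising model (RFIM), the $\phi_x$ are i.i.d. We study the influence of the boundary on a site $x\in\Lambda$,
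\[
\delta_\Lambda(x):=\frac12\sup_{\gamma,\gamma'}|\avg{\sigma_x}_\gamma-\avg{\sigma_x}_{\gamma'}|.
\]
Let $B_n(x):=x+\{-n,\ldots,n\}^2$ and $B_n:=B_n(0)$.

Imry and Ma \cite{im} predicted that $\ee\delta_{B_n}(0)\to0$ however weak the disorder, and Aizenman and Wehr \cite{aw} proved it. For a Gaussian field of variance $v$, Chatterjee \cite{cha} obtained the first rate, of order $(\log\log n)^{-1/2}$. Aizenman and Peled \cite{ap} improved this to a power law, for any finite range. Exponential decay was then proved for the nearest neighbor model by Ding and Xia \cite{dx} and by Aizenman, Harel and Peled \cite{ahp}. Both proofs use planarity to verify the tortuosity criterion of Aizenman and Burchard \cite{ab}. By quantifying that criterion, Bar-Nir \cite{bn} showed that the decay length, meaning the inverse of the exponential rate, is at most $\exp(\exp(C/v))$ for small $v$.

A much smaller scale is known to govern the onset of decay. Ding and Wirth \cite{dw} proved that for a centered field, $\ee\delta_{B_n}(0)$ falls below any fixed level by the time $n$ reaches $\exp(Cv^{-2/3})$. They showed that this is sharp at zero temperature, and sharpness was extended to all temperatures below the critical one in \cite{dz, dhx}. Su and Sun \cite{ss} have recently proved an analogue for the random bond Potts model. These upper bounds need the influence to be of constant order, and Ding and Wirth asked whether the same scale governs the exponential rate \cite[Remark 1.5]{dw}. The first two theorems show that it does.

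\begin{thm}\label{mainthm}
Let the field be Gaussian with any mean and with variance $v>0$, and let $\beta\in[0,\infty]$. If $x\in\Lambda$ is at $\ell^\infty$ distance $n$ from $\zz^2\setminus\Lambda$, then
\[
\ee\delta_\Lambda(x)\le 8e^{-n/\xi},\qquad \xi:=\exp(C(1+v^{-2/3})),
\]
where $C$ depends only on the range $r$.
\end{thm}

Beyond the nearest neighbor model, even exponential decay at weak disorder appears to be new. By \cite[Theorem 1.3]{dhx}, the exponent $2/3$ in this inequality cannot be lowered at any temperature below the critical one. That fact alone says nothing about the rate as $n\to\infty$, which is the subject of the next result.

\begin{thm}\label{lowerthm}
There are $c,v_0>0$ such that for the nearest neighbor model with $\beta=\infty$ and a centered Gaussian field of variance $v\le v_0$,
\[
\liminf_{n\to\infty}\frac1n\log\ee\delta_{B_n}(0)\ge-\exp(-cv^{-2/3}).
\]
\end{thm}

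The other question raised in \cite{cha} is whether a rate can be proved for non-Gaussian fields. At positive temperature, no assumption on the field is needed. In particular, the following theorem covers fields that take only two values.

\begin{thm}\label{genthm}
Consider the nearest neighbor model with $\beta<\infty$, and let the field have any distribution $\nu$ other than a point mass. There is $\xi=\xi(\beta,\nu)<\infty$ such that $\ee\delta_\Lambda(x)\le 8e^{-n/\xi}$ for all $\Lambda$, $x$ and $n$ as in Theorem \ref{mainthm}.
\end{thm}

Some questions remain. The proof of Theorem \ref{genthm} does not reach $\beta=\infty$, and does not give the exponent $2/3$ for weak fields with a general distribution. Also, Theorem \ref{lowerthm} should hold at all temperatures below the critical one, but it is proved here only at zero temperature.

\section{Sketch of the proof}
This section describes the proof of Theorem \ref{mainthm} informally. Take $\beta=\infty$, let $\ep=\sqrt v$ be small, and put $d(L):=\ee\delta_{B_L}(0)$. A percolation argument gives exponential decay as soon as $L^2d(L)$ is small. So it is enough to show that beyond the scale $\exp(C\ep^{-4/3})$, the ratio $d(20L)/d(L)$ is less than a small constant.

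Aizenman and Peled \cite{ap} observed that $\ep Ld(20L)\le C\ee\tau$, where $\tau$ is the extra energy needed to put opposite boundary conditions on the two sides of an annulus of scale $L$. To bound $\tau$, take the ground states of the annulus with minus and plus boundary conditions, and exchange them inside a closed curve. The cost is of the order of the number of disagreements on the curve, and so $\ee\tau\le CLd(L)$. We have to improve this by a factor much smaller than $\ep$.

The improvement comes from bending the curve. Displacing the middle of a segment of length $\ell$ by $\theta\ell$ adds about $\theta^2\ell$ to its length, and sweeps out a region whose total field is of order $\ep\sqrt\theta\,\ell$. After $N=\theta^{-2}$ rounds of bending, the length has grown by a bounded factor, while the fields encountered add up to $\ep N^{3/4}$ per unit length. This is the mechanism of Leighton and Shor \cite{ls}, which Ding and Wirth \cite{dw} brought to the RFIM. The difficulty here is that only the disagreements feel the field. They may be very rare, and they move when the field is perturbed.

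We deal with this by letting the two configurations pay to remove disagreements. Minimize, over all pairs of configurations, their excess energy over the ground states plus $\lambda$ times the cost of exchanging them inside a randomly bent polygon. Let $\psi(\lambda)$ be the expected minimum. Then $\ee\tau\le2\psi(1/2)$ and $\psi(\lambda)\le C\lambda Ld(L)$. We will show that if $\ep N^{3/4}\ge D$, then
\begin{equation}\label{sketch}
\psi(D\lambda)\le C\psi(\lambda)+\text{a small error},
\end{equation}
where $C$ does not depend on $D$. Taking $D$ to be a large power of $C$ and iterating gives the missing factor.

To prove \eqref{sketch}, surround each side of the polygon by a thin rhombus, and let the exchanged pair relax freely inside the rhombi. Every bend shrinks the rhombi and raises the minimum, and the expected increments add up to at most $\psi(\lambda)$. Now compare the minimizers for the upward and downward bends of one side, with the field between the two bends slightly raised for one and slightly lowered for the other. Taking their pointwise minimum and maximum shows that the increment controls the number of disagreements that survive this perturbation. Consequently, only about $\psi(\lambda)/(\lambda\ep N^{3/4})$ disagreements on the final polygon survive. The others can be removed cheaply, using the perturbed minimizers themselves. The resulting pair is a competitor for the problem with parameter $D\lambda$, which gives \eqref{sketch}.

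This argument uses only that the energy is local and submodular. At positive temperature, we write the free energy as the minimum of a functional with the same two properties, and then no change is needed.

\section{Proof details}\label{proofs}
We now prove Theorem \ref{mainthm}. Until the last step, $\beta\in(0,\infty)$. The letter $C$ denotes constants that depend only on $r$. All that we use about the field is that $\phi_x=h(g_x)$, where the $g_x$ are i.i.d.~standard Gaussian and $h(t)-\ep t$ is nondecreasing. For a Gaussian field we take $\ep:=\min(\sqrt v,\ep_0)$, where $\ep_0>0$ is a small constant depending only on $r$.

By the FKG inequality, the Gibbs measure is increasing in the field and in the boundary condition. Hence $\delta_\Lambda(x)=\frac12(\avg{\sigma_x}_+-\avg{\sigma_x}_-)$, and this is nonincreasing in $\Lambda$. Define
\[
F^\gamma_\Lambda:=-\frac1\beta\log\sum_\sigma e^{-\beta H_\phi(\sigma)},\qquad \Delta_\Lambda:=F^-_\Lambda-F^+_\Lambda,
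\]
so that $\partial\Delta_\Lambda/\partial\phi_x=2\delta_\Lambda(x)$. Let $\Phi$ be the standard Gaussian distribution function. If $\eta$ is standard Gaussian and $f$ is bounded and nondecreasing, then
\begin{equation}\label{ibp}
\ee(\eta f(\eta))=\int\Phi'(t)\,df(t).
\end{equation}
It follows that $\ee(g_x\Delta_\Lambda)$ is nonincreasing in $\Lambda\ni x$. We measure influence by $m(L):=\ee(g_0\Delta_{B_L})$. By \eqref{ibp} and the bound $|\Delta_{B_L}|\le CL$,
\begin{equation}\label{mdelta}
2\ep\,\ee\delta_{B_L}(0)\le m(L)\le CL.
\end{equation}

Our first ingredient is a finite size criterion. It is essentially contained in \cite{ahp}; a proof is included to cover our setting.

\begin{lmm}\label{fslmm}
The following hold for any i.i.d.~field.
\begin{enumerate}[\upshape(a)]
\item Let $\gamma\ge\gamma'$, and let $\sigma,\sigma'$ be independent samples with these boundary conditions. Independently, declare each pair $\{y,z\}$ open with probability $1-e^{-4\beta J_{yz}}$. Then $\frac12(\avg{\sigma_x}_\gamma-\avg{\sigma_x}_{\gamma'})$ is the probability that $x$ is joined to $\zz^2\setminus\Lambda$ by an open path on which $\sigma>\sigma'$.
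\item If $L\ge r$ and $L^2\ee\delta_{B_L}(0)\le(8e)^{-25}$, then $\ee\delta_\Lambda(x)\le8e^{-n/L}$ for all $\Lambda,x,n$ as in Theorem \ref{mainthm}.
\end{enumerate}
\end{lmm}
\begin{proof}
Condition on the set where $\sigma\ne\sigma'$ and on the common spins elsewhere. On that set, $\sigma$ is an Ising model with couplings $2J$, zero field and plus boundary condition. The Edwards--Sokal coupling \cite{es} now gives (a).

For (b), use (a) with plus and minus boundary conditions. Tile $\zz^2$ by $L\times L$ squares. For a tile $Q$, let $Q^*$ be the union of $Q$ and its eight neighbors. Call $Q$ crossed if a path as in (a) joins $Q$ to $\zz^2\setminus Q^*$. This event is increasing in $\sigma$ and decreasing in $\sigma'$. So if $Q^*\subseteq\Lambda$, its conditional probability, given the spins outside $Q^*$ and the pairs not meeting $Q^*$, is at most $\sum_{y\in Q}\delta_{B_L(y)}(y)$. This bound depends only on the field in $Q^*$. A path from $x$ to $\zz^2\setminus\Lambda$ yields a self-avoiding chain of $k:=\lfloor n/L\rfloor-1$ crossed tiles with $Q^*\subseteq\Lambda$, starting at the tile of $x$. There are at most $8^k$ chains. In each, at least $k/25$ tiles are congruent modulo $5L$, and for these the bounds multiply and are independent. Thus $\ee\delta_\Lambda(x)\le e^{-k}$.
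\end{proof}

Most of the work goes into verifying the hypothesis of part (b), which will follow from the next lemma.

\begin{lmm}\label{mainlmm}
If $\ep_0$ is small enough, there is an integer $N$ with $\ep^{-4/3}\le N\le C\ep^{-4/3}$ such that for all $L\ge e^{8N}$,
\begin{equation}\label{contract}
m(20L)\le e^{-30}m(L)+e^{-90N}.
\end{equation}
\end{lmm}

We prove this through a sequence of lemmas. Fix an integer $N\ge\ep^{-4/3}$, which is large since $\ep_0$ is small, and an integer $L\ge e^{8N}$. Let $A:=B_{10L}\setminus B_L$. Write $F^{++},F^{+-},F^{-+},F^{--}$ for the free energies of $A$, where the first sign is the boundary condition on $B_L$ and the second is the one outside $B_{10L}$. Put
\[
\Delta:=\Delta_A=F^{--}-F^{++},\qquad \tau:=F^{+-}+F^{-+}-F^{++}-F^{--}.
\]
We begin with a form of the inequality of Aizenman and Peled \cite{ap}.

\begin{lmm}\label{aplmm}
We have $\tau\ge0$ and $m(20L)\le\ee\tau/L$.
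\end{lmm}
\begin{proof}
The function $\Delta_{B_{10L}}$ is nondecreasing in the fields on $B_L$. As they all tend to $-\infty$ or to $+\infty$, it tends to $F^{--}-F^{-+}$ or to $F^{+-}-F^{++}$. These limits differ by $\tau$ and do not depend on the fields in $B_L$. Since $B_{10L}\subseteq B_{20L}(x)$ for $x\in B_L$,
\[
|B_L|\,m(20L)\le\ee\biggl(\Delta_{B_{10L}}\sum_{x\in B_L}g_x\biggr)\le|B_L|^{1/2}\,\ee\tau.\qedhere
\]
\end{proof}

Next we express the free energies as minima. Order the sites of $A$, and let $\omega=(\omega_x)_{x\in A}$ range over $[0,1]^A$ with Lebesgue measure. Integrals with no variable indicated are over $\omega$. A \emph{strategy} is a family $p=(p_x)_{x\in\zz^2}$ of measurable $[0,1]$-valued functions of $\omega$ with two properties. For $x\in A$, the function $p_x$ depends only on $(\omega_y)_{y<x}$. For $x\notin A$, it is the constant $0$ or $1$. A strategy defines a configuration $\sigma^p$. For $x\in A$, set $\sigma^p_x=1$ if $\omega_x<p_x$ and $\sigma_x^p=-1$ otherwise. For $x\notin A$, set $\sigma^p_x=2p_x-1$; this is the boundary condition of $p$. With $s(t):=-t\log t-(1-t)\log(1-t)$, define
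\[
\mh_\phi(p):=\int\biggl(H_\phi(\sigma^p)-\frac1\beta\sum_{x\in A}s(p_x)\biggr).
\]
Pointwise minima $p\wedge q$ and maxima $p\vee q$ of strategies are strategies. A similar coupling underlies the transport proof of the four functions theorem in \cite{grst}.

\begin{lmm}\label{stratlmm}
\begin{enumerate}[\upshape(a)]
\item The minimum of $\mh_\phi$ over strategies with boundary condition $\gamma$ is $F_A^\gamma$. For minus and plus boundary conditions there are minimizers $p^\circ(\phi)\le q^\circ(\phi)$, nondecreasing in $\phi$, such that $\int(q^\circ_x-p^\circ_x)=\delta_A(x)$ for $x\in A$.
\item If $\phi\le\phi'$, then for all strategies $p$ and $q$,
\[
\mh_\phi(q\wedge p)+\mh_{\phi'}(q\vee p)\le\mh_\phi(q)+\mh_{\phi'}(p)-2\sum_{x\in A}(\phi'_x-\phi_x)\int(q_x-p_x)_+.
\]
\end{enumerate}
\end{lmm}
\begin{proof}
The spins before $x$ are functions of $(\omega_y)_{y<x}$. So by the chain rule, the entropy of $\sigma^p$ is at least $\sum_x\int s(p_x)$. The Gibbs variational principle gives $\mh_\phi(p)\ge F_A^\gamma$. Equality holds when $p_x$ is the conditional Gibbs probability of $\sigma_x=1$ given the earlier spins. Let $p^\circ$ and $q^\circ$ be these strategies. Their monotonicity follows from FKG, by induction along the order.

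For (b), note that $\sigma^{q\wedge p}=\sigma^q\wedge\sigma^p$ and $\sigma^{q\vee p}=\sigma^q\vee\sigma^p$. The entropy terms on the two sides are equal, the interaction terms are submodular, and the field terms produce the last sum.
\end{proof}

We now construct the random polygon, by a variant of the construction in \cite{dw}. Let $\theta:=N^{-1/2}$. Given an oriented segment $e$ of length $\ell$, let $(s,t)$ denote the point at distance $s\ell$ along $e$ and at signed distance $t\theta\ell$ from it. The \emph{rhombus} of $e$ is $\{|t|\le20\min(s,1-s)\}$. The \emph{window} of $e$ is the set of lattice points with $0.4\le s\le0.6$ and $|t|\le1/2$. To \emph{refine} $e$, replace it by the path through
\[
(0,0),\ (0.1,0),\ (0.2+a,b),\ (0.7+a,b),\ (0.9,0),\ (1,0),
\]
and cut each of the five pieces into $100$ equal segments, the children of $e$. With probability $1/3$ each, $(a,b)$ equals $(0,1)$, equals $(0,-1)$, or is uniform on $[0,0.1]\times[-1/4,1/4]$. We call these the up move, the down move and the uniform move.

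Start with the four sides of $[-5L,5L]^2$. At each of $N$ \emph{levels}, refine all current sides one at a time, independently of each other and of the field. Number these \emph{steps} $i=1,\ldots,T$. Let $\ell_i$ and $U_i$ be the length and the window of the side refined at step $i$. Let $\Gamma$ be the set of lattice points within distance $r$ of the final polygon. Put $c_0:=1/200$.

\begin{lmm}\label{geomlmm}
If $N$ is large enough, depending on $r$, the following hold.
\begin{enumerate}[\upshape(a)]
\item At all times the polygon is simple, its length is at most $40e^{10}L$, and its sides have length at least $1000r/\theta$. Their rhombi have disjoint interiors and lie within distance $L$ of the initial polygon. A point that is in no rhombus remains so at later times, and stays on the same side of the polygon.
\item After an up or down move at step $i$, no rhombus meets the $r$-neighborhood of $U_i$. This neighborhood is inside the polygon for one of the two moves and outside for the other.
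\item We have $\theta\ell_i^2/10\le|U_i|\le\theta\ell_i^2$. Given the first $i-1$ steps, each $x\in U_i$ belongs to $\Gamma$ with probability at most $C/(\theta\ell_i)$.
\item We have $|\Gamma|\le CL$. The expected number of points of $\Gamma$ that lie in fewer than $2c_0N$ windows is at most $CLe^{-c_0N}$.
\end{enumerate}
\end{lmm}
\begin{proof}
The children of $e$ have lengths between $\ell/1000$ and $\ell/200$, and total length at most $(1+10\theta^2)\ell$. Since $e^8>1000$, this gives the bounds on lengths and on $|\Gamma|$. The rhombus of a child lies within distance $\theta\ell/20$ of the child, and has the same projection on $e$ because $\theta$ is small. So these rhombi have disjoint interiors. They lie in the rhombus of $e$: this is clear for the first and last pieces, and the others lie in $\{0.1\le s\le0.9,\ |t|\le1.05\}$. Now (a) follows by induction. For (b), the $r$-neighborhood of the window lies in $\{0.39\le s\le0.61,\ |t|\le0.51\}$, between the up and down paths.

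The window comes from a rectangle of area $\theta\ell^2/5$ with long sides, which gives its size. A point of the window can be within distance $r$ of the final polygon only after a uniform move, and only through the descendants of the middle piece. These form a curve of length at most $C\ell$, translated by an independent vector that is uniform on a rectangle of area $\theta\ell^2/20$. The $r$-neighborhood of the curve has area at most $C\ell$. This proves (c).

Call a child central if it comes from a uniform move and lies in $\{0.45\le s\le0.55\}$. Every lattice point within distance $r$ of its rhombus belongs to the window of its parent. The expected total length of the central children is at least $0.03\ell$. Weight each segment by its length times $e^{-k}$, where $k$ counts the central segments among itself and its ancestors. Each level multiplies the expected total weight by at most $1+10\theta^2-0.03(1-e^{-1})\le e^{-3c_0}$. So the final sides with $k<2c_0N$ have expected total length at most $40Le^{-c_0N}$, which gives (d).
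\end{proof}

By part (a), any site $x$ within distance $L$ of a rhombus satisfies $B_L(x)\subseteq A$. For such sites,
\begin{equation}\label{local}
\ee(g_x\Delta)\le m(L),\qquad\ee\delta_A(x)\le m(L)/\ep.
\end{equation}

We come to the variational problem. Fix $\lambda\in(0,1/2]$. A quadruple $X=(p,q,u,u')$ of strategies is \emph{admissible} for a polygon if $p$ has minus and $q$ has plus boundary condition, and at each site $x$ that is in no rhombus,
\begin{equation}\label{glue}
(u_x,u'_x)=\begin{cases}(q_x,p_x)&\text{if $x$ is inside the polygon,}\\(p_x,q_x)&\text{otherwise.}\end{cases}
\end{equation}
Thus $u$ and $u'$ have the two mixed boundary conditions. Define
\[
\me_\phi(X):=(1-\lambda)(\mh_\phi(p)+\mh_\phi(q))+\lambda(\mh_\phi(u)+\mh_\phi(u'))-F^{--}-F^{++}.
\]
For a strategy $p$ with plus or minus boundary condition, let $\pi(p)\ge0$ be the excess of $\mh_\phi(p)$ over the corresponding free energy. By Lemma \ref{stratlmm}(a),
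\begin{equation}\label{lowerE}
\me_\phi(X)\ge\tfrac12(\pi(p)+\pi(q))+\lambda\tau.
\end{equation}
The set $\mf$ of admissible quadruples is closed under componentwise $\wedge$ and $\vee$. So Lemma \ref{stratlmm}(b) shows that for $X,Y\in\mf$,
\begin{equation}\label{join}
\max\{\me_\phi(X\wedge Y),\,\me_\phi(X\vee Y)\}\le\me_\phi(X)+\me_\phi(Y)-\inf_{\mf}\me_\phi.
\end{equation}
The infimum is attained. Indeed, if $X_k$ is within $2^{-k}$ of it, then $X_k\vee\cdots\vee X_l$ is within $2^{1-k}$, and so $\limsup X_k$ is a minimizer by bounded convergence. We fix one minimizer for each pair $(\mf,\phi)$. For given $g$, only finitely many such pairs will occur, and the minimizers will be eliminated before we average over $g$. So no measurable selection is needed.

Let $\mf_i$ be the admissible set after step $i$. Let $\mf_i^+$ and $\mf_i^-$ be the sets that would result from an up or a down move at step $i$. All three are contained in $\mf_{i-1}$, by Lemma \ref{geomlmm}(a). Let $\Psi_i(\phi)$ and $\Psi_i^\pm(\phi)$ be the corresponding minima of $\me_\phi$, and put
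\[
D_i^\pm(\phi):=\Psi_i^\pm(\phi)-\Psi_{i-1}(\phi)\ge0,\qquad\psi(\lambda):=\ee\Psi_T(\phi).
\]
The sequence $\Psi_i$ is nonnegative and nondecreasing, and each of the two moves has probability $1/3$. Together with \eqref{lowerE}, this gives
\begin{equation}\label{telescope}
\ee\sum_{i=1}^T(D_i^+(\phi)+D_i^-(\phi))\le3\psi(\lambda),\qquad\ee\tau\le2\psi(1/2).
\end{equation}

For an upper bound, take strategies $p\le q$ with minus and plus boundary conditions, and define $u,u'$ by \eqref{glue} at every site, using the final polygon. The entropy and field terms are unaffected by this exchange. A pair $\{x,y\}$ with exactly one site inside the polygon costs $J_{xy}\int(\sigma^q_x-\sigma^p_x)(\sigma^q_y-\sigma^p_y)$. Therefore
\begin{equation}\label{swap}
\Psi_T(\phi)\le\pi(p)+\pi(q)+C\lambda\sum_{x\in\Gamma}\int(q_x-p_x).
\end{equation}
Choosing $p^\circ$ and $q^\circ$, we get
\begin{equation}\label{trivial}
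\psi(\lambda)\le C\lambda Lm(L)/\ep.
\end{equation}

The next lemma moves a quadruple from one field to another. What matters is that the price is an increment of $\Delta$, which is small when influences are small. A strategy in place of a quadruple stands for four copies of itself.

\begin{lmm}\label{translmm}
Let $\phi\le\phi'$ and $X\in\mf$. Then $X\wedge q^\circ(\phi)$ and $X\vee p^\circ(\phi')$ belong to $\mf$, and
\begin{align*}
\me_\phi(X\wedge q^\circ(\phi))&\le\me_{\phi'}(X)+\Delta(\phi')-\Delta(\phi),\\
\me_{\phi'}(X\vee p^\circ(\phi'))&\le\me_{\phi}(X)+\Delta(\phi')-\Delta(\phi).
\end{align*}
In particular, the minima of $\me_\phi$ and $\me_{\phi'}$ over $\mf$ differ by at most $\Delta(\phi')-\Delta(\phi)$.
\end{lmm}
\begin{proof}
Admissibility is clear. If $p$ is any component of $X$, then $p\vee q^\circ(\phi)$ has plus boundary condition. So by Lemma \ref{stratlmm},
\[
\mh_\phi(p\wedge q^\circ(\phi))\le\mh_{\phi'}(p)+F^{++}(\phi)-F^{++}(\phi').
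\]
Adding these four inequalities with their weights, which sum to $2$, gives the first claim. The second is symmetric.
\end{proof}

For each step $i$, let $\phi^{i,\pm}$ be the field obtained by adding $\pm|U_i|^{-1/2}$ to $g_x$ for all $x\in U_i$. Let $X^{i,\pm}$ be the minimizer of $\me_{\phi^{i,\pm}}$ over $\mf_i^\pm$. Let $p^i$ be the first component of $X^{i,+}$ and $q^i$ the second component of $X^{i,-}$. Then
\[
w^i_x:=\int(q^i_x-p^i_x)_+
\]
measures the disagreement at $x$ that survives the perturbation. It depends only on $g$ and the first $i-1$ steps. The following two lemmas say that the surviving disagreement is small, and that the rest can be removed cheaply.

\begin{lmm}\label{gainlmm}
For every step $i$,
\[
2\lambda\sum_{x\in U_i}(\phi^{i,+}_x-\phi^{i,-}_x)\,w^i_x\le D_i^+(\phi^{i,+})+D_i^-(\phi^{i,-}).
\]
\end{lmm}
\begin{proof}
Both $X^{i,-}\wedge X^{i,+}$ and $X^{i,-}\vee X^{i,+}$ belong to $\mf_{i-1}$. Evaluate the first in the field $\phi^{i,-}$ and the second in the field $\phi^{i,+}$, and apply Lemma \ref{stratlmm}(b) to each of the four components. By Lemma \ref{geomlmm}(b), one of the last two components equals $q^i$ on $U_i$ in $X^{i,-}$ and equals $p^i$ on $U_i$ in $X^{i,+}$. Keeping the negative term for this component only, we obtain
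\begin{multline*}
\Psi_{i-1}(\phi^{i,-})+\Psi_{i-1}(\phi^{i,+})\\
\le\Psi_i^-(\phi^{i,-})+\Psi_i^+(\phi^{i,+})-2\lambda\sum_{x\in U_i}(\phi^{i,+}_x-\phi^{i,-}_x)\,w^i_x.\qedhere
\end{multline*}
\end{proof}

\begin{lmm}\label{prunelmm}
Let $I$ be any set of steps. There are strategies $p\le q$ with minus and plus boundary conditions such that $q-p\le q^\circ(\phi)-p^\circ(\phi)$, $q-p\le(q^i-p^i)_+$ for every $i\in I$, and
\[
\pi(p)+\pi(q)\le6\Psi_T(\phi)+8\sum_{i\in I}\bigl(D_i^+(\phi)+D_i^-(\phi)+\Delta(\phi^{i,+})-\Delta(\phi^{i,-})\bigr).
\]
\end{lmm}
\begin{proof}
Write $p^\circ=p^\circ(\phi)$ and $q^\circ=q^\circ(\phi)$. Let $Y^{i,+}:=X^{i,+}\wedge q^\circ$ and $Y^{i,-}:=X^{i,-}\vee p^\circ$. These belong to $\mf_{i-1}$, and two applications of Lemma \ref{translmm} give
\begin{equation}\label{ybound}
\me_\phi(Y^{i,\pm})-\Psi_{i-1}(\phi)\le D_i^\pm(\phi)+2|\Delta(\phi^{i,\pm})-\Delta(\phi)|.
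\end{equation}
Start from the minimizer of $\me_\phi$ over $\mf_T$, and take its maximum with the $Y^{i,+}$, $i\in I$, one at a time in \emph{decreasing} order of $i$. When $Y^{i,+}$ is added, the current quadruple belongs to $\mf_{i-1}$. So by \eqref{join}, its energy grows by at most the right side of \eqref{ybound}. Call the result $Z^+$. Define $Z^-$ in the same way, using minima and the $Y^{i,-}$.

Let $p^*$ be the first component of $Z^+$ and $q^*$ the second component of $Z^-$. Put
\[
q:=q^*\wedge q^\circ,\qquad p:=(p^*\vee p^\circ)\wedge q.
\]
By Lemma \ref{stratlmm}(b), $\pi$ is subadditive under $\wedge$ and $\vee$, and $\pi(p^\circ)=\pi(q^\circ)=0$. Hence by \eqref{lowerE},
\[
\pi(p)+\pi(q)\le\pi(p^*)+2\pi(q^*)\le2\me_\phi(Z^+)+4\me_\phi(Z^-),
\]
which gives the stated bound. Next, $q-p=(q-(p^*\vee p^\circ))_+\le q^\circ-p^\circ$. Finally, for $i\in I$ we have $q\le(q^i\vee p^\circ)\wedge q^\circ$ and $p^*\vee p^\circ\ge(p^i\wedge q^\circ)\vee p^\circ$. The right sides are the truncations of $q^i$ and $p^i$ to the interval $[p^\circ,q^\circ]$. Truncation is monotone and $1$-Lipschitz, so $q-p\le(q^i-p^i)_+$.
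\end{proof}

Averaging these two lemmas gives the precise form of \eqref{sketch}.

\begin{lmm}\label{renormlmm}
For all $\lambda,\lambda'\in(0,1/2]$,
\[
\psi(\lambda')\le C\biggl(1+\frac{\lambda'}{\lambda\ep N^{3/4}}\biggr)\psi(\lambda)+CL\bigl(N^{-1/8}m(L)+e^{-100N}\bigr).
\]
\end{lmm}
\begin{proof}
All minimizers below are for the parameter $\lambda$. Let $\eta_i:=|U_i|^{-1/2}\sum_{x\in U_i}g_x$, and call step $i$ \emph{typical} if $|\eta_i|\le300$. We first record three estimates in which the polygons are fixed and only the field is averaged. Passing to $\phi^{i,\pm}$ shifts the standard Gaussian $\eta_i$ by $\pm1$ and fixes the orthogonal part of $g$. So for any $f\ge0$,
\begin{equation}\label{shift}
\ee\bigl(1_{\{|\eta_i|\le302\}}f(\phi^{i,\pm})\bigr)\le C\,\ee f(\phi).
\end{equation}
Since $\Delta$ is nondecreasing in $\eta_i$, \eqref{ibp} and \eqref{local} give
\begin{equation}\label{charge}
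\ee\bigl(1_{\{|\eta_i|\le300\}}(\Delta(\phi^{i,+})-\Delta(\phi^{i,-}))\bigr)\le C\,\ee(\eta_i\Delta)\le C|U_i|^{1/2}m(L).
\end{equation}
The constants in these two bounds do not depend on $r$.

For the third estimate, fix a site $x$. The windows containing $x$ belong to a nested sequence of rhombi, with at most one per level. If two of them are $k$ levels apart, the corresponding $\eta_i$ have covariance at most $4\cdot200^{-k}$, by Lemma \ref{geomlmm}(c). So a signed sum of $l$ of these variables has variance at most $2l$. A union bound over subsets and signs gives
\begin{equation}\label{atypical}
\pp(x\text{ lies in at least $c_0N$ atypical windows})\le3^Ne^{-300^2c_0N/4}\le e^{-100N}.
\end{equation}

Now let $j:=\lceil N^{1/8}\rceil$, and draw $j$ levels uniformly from $\{1,\ldots,N\}$, independently of each other and of everything else. Let $I$ be the set of typical steps at these levels, and take $p,q$ from Lemma \ref{prunelmm}. At any one level, $\sum|U_i|^{1/2}\le40e^{10}\sqrt\theta L$. So by \eqref{telescope} and \eqref{charge}, the bound on $\pi(p)+\pi(q)$ in Lemma \ref{prunelmm} has expectation at most
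\begin{equation}\label{price}
C\psi(\lambda)+CjN^{-1/4}Lm(L).
\end{equation}

Suppose that $x\in\Gamma$ lies in at least $c_0N$ typical windows. With probability at least $1-e^{-c_0j}$, one of the drawn levels has such a window, and the first one to be drawn is uniform among them. Hence the average of $\int(q_x-p_x)$ over the draws is at most
\begin{equation}\label{cover}
\frac1{c_0N}\sum_{i\text{ typical},\ x\in U_i}w^i_x+e^{-c_0j}\delta_A(x).
\end{equation}
Any other $x\in\Gamma$ lies in fewer than $2c_0N$ windows or in at least $c_0N$ atypical ones. We bound $\int(q_x-p_x)$ by $\delta_A(x)$ in the first case and by $1$ in the second. By Lemma \ref{geomlmm}(d), \eqref{local} and \eqref{atypical}, these sites and the last term of \eqref{cover} contribute at most
\begin{equation}\label{uncovered}
CL\bigl((e^{-c_0j}+e^{-c_0N})m(L)/\ep+e^{-100N}\bigr)
\end{equation}
to the expectation of $\sum_{x\in\Gamma}\int(q_x-p_x)$.

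It remains to sum the first term of \eqref{cover}. On $U_i$ we have $\phi^{i,+}_x-\phi^{i,-}_x\ge2\ep|U_i|^{-1/2}$. So Lemma \ref{gainlmm} and \eqref{shift} show that, given the first $i-1$ steps,
\begin{equation}\label{survive}
\ee\biggl(1_{\{i\text{ typical}\}}\sum_{x\in U_i}w^i_x\biggr)\le\frac{C|U_i|^{1/2}}{\lambda\ep}\,\ee(D_i^+(\phi)+D_i^-(\phi)).
\end{equation}
Given these steps and the field, each $x\in U_i$ belongs to $\Gamma$ with probability at most $C/(\theta\ell_i)\le C\theta^{-1/2}|U_i|^{-1/2}$. By \eqref{telescope}, the total contribution is therefore at most
\begin{equation}\label{maincover}
\frac{C\psi(\lambda)}{\lambda\ep N\sqrt\theta}=\frac{C\psi(\lambda)}{\lambda\ep N^{3/4}}.
\end{equation}
Insert \eqref{price}, \eqref{uncovered} and \eqref{maincover} in \eqref{swap}, taken with the parameter $\lambda'$. Since $1/\ep\le N^{3/4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlmm}]
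Let $C_1\ge2$ be at least twice the constant in Lemma \ref{renormlmm}. Put $D:=C_1^{20}$ and $N:=\lceil(D/\ep)^{4/3}\rceil$. For $\lambda\le1/(2D)$, that lemma gives
\[
\psi(D\lambda)\le C_1\psi(\lambda)+CL\bigl(N^{-1/8}m(L)+e^{-100N}\bigr).
\]
Iterate this $k$ times, where $k$ is the least integer with $C_1^k\ge N^{1/16}$. Since $D^{-k}\le N^{-5/4}$, \eqref{trivial} gives $\psi(D^{-k}/2)\le CN^{-1/2}Lm(L)$. Thus
\[
\psi(1/2)\le CL\bigl(N^{-1/16}m(L)+e^{-99N}\bigr).
\]
By Lemma \ref{aplmm} and \eqref{telescope}, $m(20L)\le2\psi(1/2)/L$. This proves \eqref{contract} if $\ep_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\beta\in(0,\infty)$. Apply \eqref{contract} $3N$ times, starting from $\lceil e^{8N}\rceil$, and bound the initial value by \eqref{mdelta}. We arrive at a scale $L\le2e^{17N}$ with $m(L)\le Ce^{-82N}$. Then
\[
L^2\,\ee\delta_{B_L}(0)\le Ce^{-48N}/\ep,
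\]
which is less than $(8e)^{-25}$ if $\ep_0$ is small. Lemma \ref{fslmm}(b) gives the result, because $N\le C(1+v^{-2/3})$. The bound does not depend on $\beta$, so it extends to $\beta=\infty$ by taking a limit with $\Lambda$ fixed. The case $\beta=0$ is trivial.
\end{proof}

\section{Proof details for general fields}
This section proves Theorem \ref{genthm}. Fix $\beta\in(0,\infty)$ and $\nu$. From now on, $C$ depends only on $\beta$ and $\nu$. If $\nu$ has atoms, a small shift of $g$ changes the field at few sites, each by a large amount. We will convert such a jump into a small field acting on many sites, by summing out a cell around it.

Choose $z$ and $t_0$ with $\nu(-\infty,z]=\Phi(t_0)\in(0,1)$. Let $\lo_x$ and $\hi_x$ have the law $\nu$ conditioned on $(-\infty,z]$ and on $(z,\infty)$, independently of each other and of $g$. Set $\phi_x:=\lo_x$ if $g_x\le t_0$ and $\phi_x:=\hi_x$ otherwise. This field is i.i.d.~with law $\nu$, and is nondecreasing in $g$. Define $m(L)$ as before. The monotonicity of $\ee(g_x\Delta_\Lambda)$, the bound $m(L)\le CL$ and Lemma \ref{aplmm} are unchanged. Let $d_x(\phi)$ be the increase of $\Delta_\Lambda(\phi)$ when the field at $x$ is changed from $\lo_x$ to $\hi_x$. Then
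\begin{equation}\label{jump}
\ee(g_x\Delta_\Lambda)=\Phi'(t_0)\,\ee d_x(\phi).
\end{equation}
The following lemma takes the place of the first inequality in \eqref{mdelta}.

\begin{lmm}\label{felmm}
For $x\in\Lambda$, we have $\ee\delta_\Lambda(x)\le C\,\ee(g_x\Delta_\Lambda)$. Moreover, if $x\in S\subseteq\Lambda$ and $E$ is an event determined by $(g_y,\lo_y,\hi_y)_{y\in S}$, then
\[
\ee(1_E\,\delta_\Lambda(x))\le K\,\pp(E)\sum_{y\in S}\ee(g_y\Delta_\Lambda),
\]
where $K$ depends only on $\beta$, $\nu$ and $|S|$.
\end{lmm}
\begin{proof}
We can write $2\delta_\Lambda(x)=\tanh\beta(\phi_x+f_+)-\tanh\beta(\phi_x+f_-)$, where $-4\le f_-\le f_+\le4$ depend only on the other fields. So $\delta_\Lambda(x)\le\beta(f_+-f_-)$. On the other hand, integrating over $\phi_x\in[\lo_x,\hi_x]$ shows that $d_x$ is at least $f_+-f_-$ times a positive function of $(\lo_x,\hi_x)$. The first claim follows by independence and \eqref{jump}.

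Let $\mu_\pm$ be the marginals on $S$ of the plus and minus Gibbs measures, and let $V$ be the oscillation of $\log(\mu_+/\mu_-)$. This does not depend on the fields in $S$. It bounds the total variation distance between $\mu_+$ and $\mu_-$, so $\ee(1_E\delta_\Lambda(x))\le\pp(E)\,\ee V$. Conversely, on an event of probability at least $1/2$ determined by the fields in $S$, all atoms of $\mu_\pm$ are bounded below in terms of $\beta$, $\nu$ and $|S|$. On this event, a monotone coupling gives $V\le K'\sum_{y\in S}\delta_\Lambda(y)$, with $K'$ depending on the same quantities. Take expectations and use the first claim.
\end{proof}

Let $\rho\ge4$ be an even integer, and let $C'$ denote constants that may also depend on $\rho$. Removing the sites with a coordinate in $\rho\zz$ splits $\zz^2$ into square \emph{cells}. We label a cell by its center $y$, and write $\partial y$ for its outer vertex boundary. Construct the polygons as before, with $2\rho$ in place of $r$ and with $N$ large depending on $\rho$. Let $\Gamma_0$ be the set of centers in $\Gamma$. By Lemma \ref{geomlmm}(a), $|\Gamma_0|\le CL/\rho$.

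Sum out the spins in all cells contained in $A$. Replace $H_\phi$ by the resulting effective Hamiltonian, and let strategies live on the remaining sites. Each summed cell contributes a function of the spins on $\partial y$, with oscillation at most $8\rho$. The free energies are unchanged, and Lemma \ref{stratlmm}(a) holds with the same proof.

The effective Hamiltonian is submodular, by the four functions theorem \cite{ad}. For $\phi\le\phi'$, put $W:=H_\phi-H_{\phi'}$. Then
\begin{equation}\label{effsub}
H_\phi(\sigma\wedge\sigma')+H_{\phi'}(\sigma\vee\sigma')\le H_\phi(\sigma)+H_{\phi'}(\sigma')-\bigl(W(\sigma\vee\sigma')-W(\sigma')\bigr).
\end{equation}
The contribution of a cell to $W$ is $\sum_x(\phi'_x-\phi_x)\avg{\sigma_x}$, where the sum is over the cell and the expectation is averaged over the segment from $\phi$ to $\phi'$. So $W$ is a sum of nondecreasing functions. Thus Lemma \ref{stratlmm}(b) holds without its last sum. This is all that was used for \eqref{join}, \eqref{telescope} and Lemmas \ref{translmm} and \ref{prunelmm}.

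When two configurations are exchanged inside the final polygon, a term of the Hamiltonian is affected only if they disagree on $\partial y$ for some $y\in\Gamma_0$. For an edge term, this is because both endpoints must disagree, and one of them is adjacent to a cell. Hence \eqref{swap} and \eqref{trivial} become
\begin{gather}
\Psi_T(\phi)\le\pi(p)+\pi(q)+C\rho\lambda\sum_{y\in\Gamma_0}\sum_{x\in\partial y}\int(q_x-p_x),\label{swap2}\\
\psi(\lambda)\le C'\lambda Lm(L).\label{trivial2}
\end{gather}

For a step $i$ and a center $y\in U_i$, let $\phi^{i,y,+}$ be $\phi^{i,+}$ with the value at $y$ set to $\hi_y$. Let $\phi^{i,y,-}$ be $\phi^{i,-}$ with the value at $y$ set to $\lo_y$. Using these fields in place of $\phi^{i,\pm}$, define $X^{i,y,\pm}$, $p^{i,y}$ and $q^{i,y}$ as before, and put
\[
\tilde w^i_y:=\sum_{x\in\partial y}\int(q^{i,y}_x-p^{i,y}_x)_+.
\]
Given $M\ge1$, call a center $y$ \emph{regular} if $|\lo_x|,|\hi_x|\le M$ throughout its cell and $\hi_y-\lo_y\ge1/M$. Call it \emph{good} if also $|g_y|\le M$. The next lemma replaces \eqref{survive}. In its proof we average over $\lo$ and $\hi$ last. Once they are fixed there are finitely many fields, so again no measurable selection is needed.

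\begin{lmm}\label{gainlmm2}
There is $\alpha=\alpha(\beta,\rho,M)>0$ such that if $N$ is large enough, then given the first $i-1$ steps,
\[
\ee\biggl(1_{\{i\text{ \rm typical}\}}\sum_{y\in U_i\text{ \rm good}}\tilde w^i_y\biggr)\le\frac{C|U_i|^{1/2}}{\lambda\alpha}\,\ee(D_i^+(\phi)+D_i^-(\phi)).
\]
\end{lmm}
\begin{proof}
Put $s:=|U_i|^{-1/2}$, and say that $y$ jumps if $|g_y-t_0|<s$. In that case $\phi^{i,y,\pm}=\phi^{i,\pm}$. By Lemma \ref{fslmm}(a), raising any one spin on $\partial y$ strictly raises $\avg{\sigma_y}$ in the cell. By compactness, the increase is bounded below when the fields in the cell lie in $[-M,M]$. So if $y$ is regular and jumps, its cell contributes at least $\alpha\sum_{x\in\partial y}(\sigma_x-\sigma'_x)_+$ to the last term of \eqref{effsub}, taken with the fields $\phi^{i,-}\le\phi^{i,+}$. Since Lemma \ref{geomlmm}(b) applies to the sites of $\partial y$, the proof of Lemma \ref{gainlmm} gives
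\begin{equation}\label{gain2}
\lambda\alpha\sum_{y\in U_i\text{ regular}}1_{\{y\text{ jumps}\}}\,\tilde w^i_y\le D_i^+(\phi^{i,+})+D_i^-(\phi^{i,-}).
\end{equation}
Now $\tilde w^i_y$, the regularity of $y$ and the variable $\eta':=\eta_i-sg_y$ do not depend on $g_y$, and $y$ jumps with probability at least $s/C$. For large $N$, we have $|\eta'|\le301$ whenever $i$ is typical and $y$ is good. Also $|\eta_i|\le302$ whenever $|\eta'|\le301$ and $y$ jumps. Hence
\[
\ee\bigl(1_{\{i\text{ typical},\ y\text{ good}\}}\tilde w^i_y\bigr)\le\frac Cs\,\ee\bigl(1_{\{|\eta_i|\le302,\ y\text{ regular and jumps}\}}\tilde w^i_y\bigr).
\]
Sum over $y$, and apply \eqref{gain2} and \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
We follow the proof of Lemma \ref{renormlmm}, with $\lambda'=1/2$ and $j:=\lceil\sqrt\rho\,\rceil$. The estimates \eqref{shift}, \eqref{charge} and \eqref{atypical} are unchanged. In the proof of Lemma \ref{prunelmm}, replace $X^{i,+}$ by
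\[
X^{i,+}\vee\bigvee_{y\in\Gamma_0\cap U_i}\bigl(X^{i,y,+}\wedge q^\circ(\phi^{i,+})\bigr),
\]
and make the symmetric replacement for $X^{i,-}$. By Lemma \ref{translmm} and \eqref{join}, this quadruple belongs to $\mf_i^+$, and its energy in the field $\phi^{i,+}$ exceeds the minimum by at most $2\sum_{y\in\Gamma_0\cap U_i}d_y(\phi^{i,+})$. Here $d_y$ refers to $\Lambda=A$. Since $q^\circ(\phi^{i,+})\ge q^\circ(\phi)$, the new $Y^{i,+}$ dominates each $X^{i,y,+}\wedge q^\circ(\phi)$. The resulting pair therefore satisfies $q-p\le(q^{i,y}-p^{i,y})_+$ for all $i\in I$ and $y\in\Gamma_0\cap U_i$. The bound on $\pi(p)+\pi(q)$ gains the term
\[
8\sum_{i\in I}\sum_{y\in\Gamma_0\cap U_i}\bigl(d_y(\phi^{i,+})+d_y(\phi^{i,-})\bigr).
\]
Each center lies in at most $j$ windows of the drawn levels. So by \eqref{shift} and \eqref{jump}, this term adds at most $CjLm(L)/\rho$ to \eqref{price}.

Now estimate the sum in \eqref{swap2} one center at a time. For a good center lying in at least $c_0N$ typical windows, \eqref{cover} holds with $\tilde w^i_y$ in place of $w^i_x$ and $\sum_{x\in\partial y}\delta_A(x)$ in place of $\delta_A(x)$. Centers lying in fewer typical windows are treated as in \eqref{uncovered}. For centers that are not good, we use Lemma \ref{felmm}, with $S$ the union of the cell and its boundary. Let $\kappa$ be the probability that a center is not good. With Lemma \ref{gainlmm2} in place of \eqref{survive}, we obtain
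\begin{align*}
\psi(1/2)&\le\biggl(C+\frac{C'}{\lambda\alpha N^{3/4}}\biggr)\psi(\lambda)+C\biggl(\frac j{N^{1/4}}+\frac j\rho+\rho e^{-c_0j}\biggr)Lm(L)\\
&\qquad+C'(\kappa+e^{-c_0N})Lm(L)+C'Le^{-100N}.
\end{align*}
Apply \eqref{trivial2} and let $\lambda\to0$. The first term becomes $C'Lm(L)/(\alpha N^{3/4})$. Choose $\rho$ large, then $M$ large so that $\kappa$ is small, and then $N$ large. Since $m(20L)\le2\psi(1/2)/L$, this proves \eqref{contract} for all large $N$ and all $L\ge e^{8N}$. The last step in the proof of Theorem \ref{mainthm} now applies, with $\ee\delta_{B_L}(0)\le Cm(L)$ supplied by Lemma \ref{felmm}.
\end{proof}

\section{Proof details for the lower bound}
To prove Theorem \ref{lowerthm}, we condition the field so that a band of width about $\exp(cv^{-2/3})$ follows the boundary condition along its whole length. In this section, $C$ and $c$ are universal constants. We write $\phi(S):=\sum_{x\in S}\phi_x$, and use the same notation for other functions. Let $\partial S$ be the edge boundary of $S$, and $\partial_QS$ the set of its edges with both endpoints in $Q$.

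We need the following bound on greedy lattice animals. It is \cite[Proposition 2.2]{dw}, and goes back to \cite{ls, tal}. It is stated there for simply connected sets, and extends to all sets by splitting into components and filling holes.

\begin{thm}[\cite{ls, tal, dw}]\label{lsthm}
Let $Q$ be an $\ell\times\ell$ square, $\ell\ge3$, carrying i.i.d.~standard Gaussian variables $g_x$. With probability at least $1/2$, we have $|g(S)|\le C(\log\ell)^{3/4}|\partial S|$ for all $S\subseteq Q$.
\end{thm}

Let $\ell:=\lfloor\exp(cv^{-2/3})\rfloor$ and $\kappa:=1/400$. Partition $\zz^2$ into \emph{blocks}, the translates of $[0,\ell)\times(0,\ell]$ by $\ell\zz^2$. Write $\phi=\bar\phi+\tilde\phi$, where $\bar\phi$ is the average over each block. The two parts are independent. If $c$ is small enough, then each block $Q$ satisfies
\begin{equation}\label{rough}
|\tilde\phi(S)|\le\kappa|\partial_QS|\quad\text{for all }S\subseteq Q
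\end{equation}
with probability at least $1/2$. To see this, we may assume $|S|\le|Q|/2$, by passing to the complement. Since $|S|\le\ell|\partial S|/2$, Theorem \ref{lsthm} gives $|\tilde\phi(S)|\le3C\sqrt v(\log\ell)^{3/4}|\partial S|$. Moreover, $|\partial S|\le9|\partial_QS|$. Indeed, if $S$ contains a full row or column of $Q$, then $|\partial_QS|\ge\ell/2$. Otherwise, every row or column that meets $S$ contains an edge of $\partial_QS$.

For $k\ge5$, let $\Lambda:=[-k\ell,k\ell)\times(-k\ell,k\ell]$, and let $W:=[-k\ell,k\ell)\times(-\ell,0]$ be the band. Consider the three rows of blocks of $\Lambda$ above $W$ and the three rows below it. Let $E$ be the event that all these blocks satisfy \eqref{rough}, that $\bar\phi\in[-1.1/\ell,-1/\ell]$ in the two rows adjacent to $W$, and that $\bar\phi\ge\ell^{-2/3}$ in the other four rows. Then $\pp(E)\ge\exp(-Ck\ell^{2/3}/v)$.

\begin{lmm}\label{outerlmm}
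Give the edges between $W$ and $\Lambda\setminus W$ coupling $1/2$, and fix all spins in $W$ and outside $\Lambda$ to the same value $s=\pm1$. If $v$ is small and $E$ occurs, then every ground state of $\Lambda\setminus W$ equals $s$ at all sites adjacent to $W$.
\end{lmm}
\begin{proof}
By symmetry, consider the part above $W$, and let $S$ be the set where the ground state is $-s$. Let $R$ be a rectangle within the lattice rows $1,\ldots,3\ell$. Let $t$ be the number of edges from $S\cap R$ to $S\setminus R$, and $P$ the total coupling of the other edges of $\partial(S\cap R)$. Flipping $S\cap R$ cannot lower the energy, so $P+s\phi(S\cap R)\le t$. By \eqref{rough},
\begin{equation}\label{flip}
(1-\kappa)P+s\bar\phi(S\cap R)\le(1+\kappa)t.
\end{equation}

Let $s=1$. Suppose that $x\in S$ lies in row $2\ell$, and put $a_j:=|S\cap B_j(x)|$. For $j<\ell$, \eqref{flip} gives $\ell^{-2/3}a_j\le2(a_{j+1}-a_j)$. For large $\ell$, this contradicts $a_\ell\le(2\ell+1)^2$. So $S$ misses row $2\ell$. Now let $R$ consist of the rows $1,\ldots,2\ell$, so that $t=0$. If $S\cap R$ meets $l$ columns, then $P\ge1.5l$ and $\bar\phi(S\cap R)\ge-1.1l$. Thus $l=0$.

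Let $s=-1$, and suppose that $(x_1,1)\in S$. Put $R_j:=[x_1-j,x_1+j]\times[1,\min(j+1,\ell)]$ and $a_j:=|S\cap R_j|$. For $j\le\ell-2$, \eqref{flip} gives $P\le2t$. So by the isoperimetric inequality,
\[
4\sqrt{a_j}\le2P+t\le5(a_{j+1}-a_j).
\]
Hence $\sqrt{a_{j+1}}\ge\sqrt{a_j}+1/3$, and $a_{\ell-1}\ge\ell^2/9$. For $j\ge\ell-1$, let $t'\le2j+1$ be the part of $t$ coming from the top of $R_j$, so that $t-t'\le a_{j+1}-a_j$. A column contributing to $t'$ contributes at least $1$ to $P$, unless it lies entirely in $S$, in which case it contributes $1/2$. So $P\ge t'-a_j/(2\ell)$. Since $s\bar\phi(S\cap R_j)\ge a_j/\ell$, \eqref{flip} yields
\[
a_{j+1}-a_j\ge\frac{a_j}{4\ell}-\kappa(2j+1).
\]
Thus $b_j:=a_j-4\kappa\ell(2j+1+8\ell)$ satisfies $b_{j+1}\ge(1+1/(4\ell))b_j$, and $b_{\ell-1}>0$. This is impossible, because $a_j$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowerthm}]
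Assume that $E$ occurs. Let $V$ consist of the sites in the top and bottom rows of $W$, together with one extra element representing the exterior of $\Lambda$. For $S\subseteq V$, fix the spins of $S$ to be plus and those of $V\setminus S$ to be minus. Let $2f(S)$ be the ground state energy of $\Lambda\setminus W$ with the couplings of Lemma \ref{outerlmm}, where an edge costs twice its coupling if its spins differ, and nothing otherwise. The function $f$ is submodular, being a partial minimum of a submodular function.

Add the elements of $V$ one at a time, and let $z_x$ be the increment of $f$ when $x$ is added, as in Edmonds' greedy algorithm \cite{ed}. By submodularity, $f(S)-f(\emptyset)\ge z(S)$, with equality for $S=V$. The vector $z$ depends only on the field outside $W$, and $|z_x|\le1/2$ for $x\in V\cap W$. Set $z_x:=0$ on the rest of $W$. Restoring the couplings to $1$ can only increase $f$, and by Lemma \ref{outerlmm} it does not change $f(\emptyset)$ or $f(V)$.

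Now consider the original model in $\Lambda$, with plus or minus boundary condition. Compare the best configuration that agrees with the boundary on all of $W$ with the best one that disagrees with it exactly on $S\subseteq W$. By the previous paragraph, the second exceeds the first in energy by at least
\begin{equation}\label{excess}
2\bigl(b(S)-|(z-\phi)(S)|\bigr),
\end{equation}
where $b(S)$ is $|\partial_WS|$ plus the number of edges from $S$ to $\zz^2\setminus\Lambda$.

Let $Q_1,\ldots,Q_{2k}$ be the blocks of $W$ from left to right. Let $E'$ be the event that they all satisfy \eqref{rough}, and that $|(z-\phi)(Q_1\cup\cdots\cup Q_i)|\le\ell/4$ for every $i$. Since $|z(Q_i)|\le\ell$, the second condition asks each $\phi(Q_i)$ in turn to fall in an interval of length $\ell/2$ inside $[-2\ell,2\ell]$. So $\pp(E'\mid E)\ge e^{-Ck/v}$.

Decompose $z=\bar z+\tilde z$ in the same way as $\phi$. In each block, $\tilde z$ is the divergence of a flow bounded by $1/2$: first spread $z$ evenly along each column, and then along each row. On $E'$, the function $\bar z-\bar\phi$ is the divergence of a horizontal flow bounded by $1/4$ that exits through the right end of $W$. Together with \eqref{rough}, this gives
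\[
|(z-\phi)(S)|\le\bigl(\tfrac12+\tfrac14+\kappa\bigr)b(S).
\]
So \eqref{excess} is positive for every nonempty $S$. Thus on $E\cap E'$, both ground states agree with their boundary conditions on $W$, and $\delta_\Lambda(0)=1$.

Given $n$, take $k:=\lfloor n/\ell\rfloor+5$, so that $B_n\subseteq\Lambda$. Then $\ee\delta_{B_n}(0)\ge\exp(-Ck\ell^{2/3}/v)$. The lower limit in the theorem is therefore at least $-C\ell^{-1/3}/v$, which has the required form for small $v$.
\end{proof}

\end{document}
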